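\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\newtheorem{ques}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\den}{\operatorname{den}}

\begin{document}
\title{Shrinking targets for self-similar measures with algebraic ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a non-atomic self-similar measure on the line with algebraic contraction ratios, and let $b\ge2$ be an integer that is multiplicatively independent of one of them. It is known that $\mu$-almost every $x$ is normal in base $b$. We prove a quantitative form of this statement, with no condition on translations, weights or overlaps.

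Given arcs with non-increasing, non-summable lengths, the sequence $b^nx \bmod 1$ almost surely hits infinitely many of them. Outside one explicit critical configuration, the number of hits has the expected size with an essentially square root error. The exception is necessary: some critical measures are carried by numbers that are normal in base $10$ but abnormally well approximated by decimal fractions.

The method also gives $\widehat\mu(u)\ll(\log|u|)^{-(d-1)/2+\eps}$, where $d$ is the multiplicative rank of the ratios. This exponent is best possible for every $d$.
\end{abstract}
\maketitle

\section{Set up}

Let $\lambda$ be Lebesgue measure on $\T=\R/\Z$. We write $|I|$ for the length of an arc or interval, $\|u\|$ for the distance from $u$ to $\Z$, and $e(u)=e^{2\pi iu}$. A real number is reduced mod $1$ whenever it is compared with a subset of $\T$.

\begin{defn}
Let $f_i(x)=r_ix+t_i$, $0<|r_i|<1$, be finitely many maps of $\R$ with no common fixed point, and let $p_i>0$ be weights with sum $1$. The probability measure satisfying $\mu=\sum_i p_i\,f_i\mu$ is called \emph{self-similar}. It has \emph{algebraic ratios} if every $r_i$ is algebraic.
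\end{defn}

Throughout, $\mu$ is such a measure with algebraic ratios. By \cite[Proposition 2.2]{FL} there is $0<\gamma\le1$ such that
\begin{equation}\label{frost}
\mu(J)\ll|J|^\gamma\quad\text{for all intervals }J.
\end{equation}
Let $F\subset\R$ be the number field generated by the $r_i$. Fix a base $b\in F$ with $b>1$, for instance an integer $b\ge2$ or $b=3/2$. Our independence hypothesis is
\begin{equation}\label{indep}
\log|r_i|/\log b\notin\Q\quad\text{for at least one }i.
\end{equation}

For integer $b$, condition \eqref{indep} implies that $\mu$-almost every $x$ is normal in base $b$. This goes back to Cassels \cite{Ca} and Schmidt \cite{Sch} for missing digit measures. It is due to Hochman and Shmerkin \cite{HS} under a separation condition, and to Algom, Baker and Shmerkin \cite{ABS} in general. Normality concerns a fixed target and comes with no rate. The problem treated here is to make it quantitative: how fast does $b^nx$ equidistribute, and which shrinking targets does it hit? The first question is among the open problems discussed in the survey \cite{Al}.

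Two kinds of answer are available. Pollington, Velani, Zafeiropoulos and Zorin \cite{PVZZ} count hits when $\widehat\mu(u)\ll(\log|u|)^{-A}$ for some $A>2$. By Solomyak \cite{So} this applies to all positive ratio vectors outside a set of dimension zero. That theorem does not decide a given system, however. The required decay fails for Pisot Bernoulli convolutions \cite{Er1} and for some systems with unequal ratios (Example \ref{slow}).

The second kind of answer concerns the middle-third Cantor measure and $b=2$, for which Velani conjectured the same zero-one law as for Lebesgue measure. After partial results, including \cite{ACY,Ba,Ban,DLWW}, the conjecture was proved by Chow and Yu \cite{CY}, who also study extensions of it. We claim nothing new for that case or for its analogues with other pairs of integer bases. To our knowledge the problem was open for general algebraic ratios. Unequal ratios turn out to produce a new obstruction, which we now describe.

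The group $\Gamma\subset\R_{>0}$ generated by $b$ and the $|r_i|$ is free abelian. Fix an isomorphism $v\colon\Gamma\to\Z^s$ and put $v(-g)=v(g)$.

\begin{defn}
The \emph{rank} $d$ is the dimension of the span of the vectors $v(r_i)$. The \emph{drift} is $\chi=\sum_ip_iv(r_i)\in\R^s$. The pair $(\mu,b)$ is \emph{critical} if $d=2$ and $\chi\in\R\,v(b)$. We put $\theta=\frac12$ for critical pairs and $\theta=0$ otherwise.
\end{defn}

Note that $\chi\ne0$, because $\sum p_i\log|r_i|<0$. For rational weights, $\chi\in\R\,v(b)$ says that $\prod|r_i|^{p_i}$ is a rational power of $b$.

\begin{defn}[Boshernitzan and Chaika \cite{BC}]
A sequence $\{y_n\}$ in $\T$ is \emph{Borel--Cantelli} (BC) if $\limsup B(y_n,a_n)$ has full Lebesgue measure whenever the radii $a_n>0$ are non-increasing and $\sum a_n=\infty$.
\end{defn}

We prove the following.
\begin{enumerate}
\item Under \eqref{indep} alone, monotone targets of infinite total length are almost surely hit infinitely often, and almost every sequence $\{b^nx\}$ is BC (Theorems \ref{div} and \ref{bc}).
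\item If moreover the pair is not critical, the convergence statement holds too, and hits can be counted with an essentially square root error (Theorem \ref{count}). For critical pairs the convergence statement can fail (Proposition \ref{crit}).
\item The optimal exponent of logarithmic Fourier decay for the class of measures of rank $d$ is $(d-1)/2$ (Theorem \ref{fourier} and Example \ref{slow}).
\end{enumerate}
Transcendental ratios are not covered.

The divergence argument follows the key idea of \cite[Lemma 2]{BC}, which its authors trace to Kurzweil. One freezes the radii on a geometric block of times and keeps only a well separated portion of the block. That portion already covers a definite share of what earlier blocks missed. Here the portion kept depends on the point $x$. The freedom to discard times matters, because the full count of hits can be too large in the critical case. The new ingredient is a second separation argument (Lemma \ref{colour}), which shows that few times need to be discarded.

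Section 2 states the shrinking target theorems and derives them from one key lemma. Section 3 proves that lemma. Section 4 applies it to Fourier decay, and Section 5 treats critical pairs. Constants $c,C>0$ and implied constants may depend on the system, on $b$, on $\gamma$, and on $\eps$ where it appears. They may change from line to line.

\section{Shrinking targets}

Condition \eqref{indep} is assumed in the three theorems of this section and in their corollaries.

\begin{thm}\label{div}
Let $I_1,I_2,\dots$ be arcs with non-increasing lengths and $\sum|I_n|=\infty$. Then for $\mu$-almost every $x$ we have $b^nx\in I_n$ for infinitely many $n$.
\end{thm}

\begin{thm}\label{bc}
For $\mu$-almost every $x$ the sequence $\{b^nx\}$ is BC.
\end{thm}

Both are proved after Lemma \ref{block}.

\begin{rem}
The centres of the arcs are arbitrary. Condition \eqref{indep} cannot simply be dropped: for $x$ in the middle-third Cantor set, $3^nx$ never enters $(\frac13,\frac23)$.
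\end{rem}

\begin{thm}\label{count}
Let $I_1,I_2,\dots$ be arcs with positive non-increasing lengths, and put $\Psi(N)=\sum_{n\le N}|I_n|$. If $(\mu,b)$ is critical, assume either that \eqref{frost} holds with $\gamma>\frac12$ or that the lengths are constant. Then for every $\eps>0$ and $\mu$-almost every $x$,
\[
\#\{1\le n\le N: b^nx\in I_n\}=\Psi(N)+O\big((1+\Psi(N))^{\frac{1+\theta}2+\eps}\big).
\]
The implied constant may depend on $x$ and on the arcs.
\end{thm}

The proof closes this section. We first record some consequences.

\begin{cor}\label{zeroone}
Suppose that $(\mu,b)$ is not critical, or that $\gamma>\frac12$. Let $\psi>0$ be non-increasing and let $y_n\in\R$. The set of $x$ with $\|b^nx-y_n\|<\psi(n)$ infinitely often has $\mu$-measure $0$ if $\sum\psi(n)<\infty$, and $\mu$-measure $1$ otherwise.
\end{cor}

\begin{cor}
Let $b$ be an integer. For $\mu$-almost every $x$, each word of length $k$ occurs $Nb^{-k}+O(N^{1/2+\eps})$ times among the first $N$ base $b$ digits of $x$ if the pair is not critical. If it is critical, this holds with error $O(N^{3/4+\eps})$.
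\end{cor}

\begin{ex}
A Bernoulli convolution with algebraic ratio $r$ has rank $1$, so it is never critical. If $1/r$ is the golden mean, a Salem number or $3/2$, both corollaries hold in every integer base.
\end{ex}

\begin{ex}
Give equal weights to $x/3$ and $(x+1)/2$. The rank is $2$, and the critical integer bases are the powers of $6$. Here one can take $\gamma=\log2/\log3>\frac12$, so Corollary \ref{zeroone} holds in every integer base. With $x/5$ in place of $x/3$, its conclusion fails in base $10$ (Example \ref{ten}).
\end{ex}

We now prepare the proofs. Choose two maps, say $f_1$ and $f_2$, with different fixed points. Then $f_1f_2-f_2f_1$ is a constant $\tau\neq0$. Products of the $r_i$ span $F$ over $\Q$, so there are compositions $g_l$ of the maps whose ratios $\zeta_l$ form a basis of $F$. By appending copies of $f_1$ on the right, we can give all the words $g_lf_1f_2$ and $g_lf_2f_1$ one common length. Replace the system by all words of that length, with the product weights, keeping $F$, $\Gamma$ and $v$. This does not affect $\mu$, $d$, \eqref{indep} or the direction of $\chi$. We now have:
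\begin{equation}\label{pairs}
\text{for each $l$ there are $i,i'$ with }r_i=r_{i'}\text{ and }t_i-t_{i'}=\tau\zeta_l .
\end{equation}
Put
\[
\Delta(u)=\max_l\|u\tau\zeta_l\|,\qquad r_*=\min_i|r_i|.
\]

Let $\omega=(\omega_1,\omega_2,\dots)$ be independent letters with law $(p_i)$. Set $\rho_0=1$ and $\rho_j=r_{\omega_1}\cdots r_{\omega_j}$. Then $X=\sum_{j\ge1}\rho_{j-1}t_{\omega_j}$ has law $\mu$. For $m\ge0$ let $S_m$ be the first $j\ge0$ with $|b^m\rho_j|<1/r_*$. Let $\G_m$ be the $\sigma$-algebra generated by the letters up to time $S_m$. These $\sigma$-algebras increase with $m$, and
\begin{equation}\label{split}
X=X_m+\rho_{S_m}X',\qquad 1\le|b^m\rho_{S_m}|<1/r_*,\qquad |X-X_m|\ll b^{-m},
\end{equation}
where $X_m$ is $\G_m$-measurable, and $X'$ has law $\mu$ and is independent of $\G_m$.

For $u\ne0$ and any arc $I$ we have $\PP(uX\in I)\ll|I|^\gamma(1+|u|^{-\gamma})$. For $|u|\le1$ this is \eqref{frost} applied to $O(1)$ intervals. For $|u|>1$, condition on the letters up to the first $j$ with $|u\rho_j|<1$. By \eqref{split} it follows that
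\begin{equation}\label{crude}
\PP(b^nX\in I\mid\G_m)\ll|I|^\gamma\big(1+b^{\gamma(m-n)}\big)\qquad(m,n\ge0).
\end{equation}

The next definition singles out the frequencies at which we cannot prove equidistribution. The constant $\eta>0$ is the one supplied by Lemma \ref{round}.

\begin{defn}
Let $|u|\ge1$ and $D\ge2$. We call $u$ \emph{$D$-poor} for $\omega$ if there is an integer $1\le k\le e^D$ such that at most $D$ indices $j\ge0$ satisfy
\[
|u\rho_j|\ge1\quad\text{and}\quad\Delta(ku\rho_j)\ge\eta .
\]
The probability of this event is denoted by $\pi_D(u)$.
\end{defn}

We write $K(D)$ for any bound of the form $\exp(C(\log D)^2)$. It absorbs constants and fixed powers of $D$. The following key lemma is proved in Section 3.

\begin{lem}\label{key}
Let $L\ge2$ and $D\ge2+(\log L)^2$.
\begin{enumerate}
\item[(a)] If $e^{L/2}\le|u|\le e^L$, then $\pi_D(u)\le L^{-(d-1)/2}K(D)$.
\item[(b)] If \eqref{indep} holds, then for every real $\xi$,
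\[
\sum_{n:\ 1\le|\xi b^n|\le e^L}\pi_D(\xi b^n)\le L^\theta K(D).
\]
\end{enumerate}
\end{lem}

To use it we condition on the ratios, a device familiar from \cite{SSS,ABS}.

\begin{lem}\label{equi}
Let $|u|\ge1$ and $D\ge2$, and let $G$ be the event that $u$ is not $D$-poor. For all integers $1\le k\le e^D$ and all arcs $I$,
\begin{align}
|\EE\,1_G\,e(kuX)|&\le e^{-cD},\label{e1}\\
\PP(G\cap\{uX\in I\})&=\PP(G)|I|+O(e^{-cD}),\label{e2}\\
\PP(uX\in I)&=|I|+O\big(\pi_D(u)|I|^\gamma+e^{-cD}\big).\label{e3}
\end{align}
\end{lem}

\begin{proof}
Put $\phi_r(y)=\EE(e(yt_{\omega_1})\mid r_{\omega_1}=r)$. Given the whole sequence of ratios, the letters are independent and $G$ is determined. Hence
\[
|\EE\,1_G\,e(kuX)|\le\EE\,1_G\prod_{j\ge0}Y_j,\qquad Y_j=|\phi_{r_{\omega_{j+1}}}(ku\rho_j)|\le1 .
\]
By \eqref{pairs},
\[
\EE|\phi_{r_{\omega_1}}(y)|=\sum_r\Big|\sum_{i:\,r_i=r}p_ie(yt_i)\Big|\le1-c\Delta(y)^2 .
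\]
Let $M_j$ be the indicator of the event that $|u\rho_j|\ge1$ and $\Delta(ku\rho_j)\ge\eta$. It depends only on $\omega_1,\dots,\omega_j$, and it vanishes beyond a deterministic index. For small $c$ we have $\EE(Y_je^{cM_j}\mid\omega_1,\dots,\omega_j)\le1$. Therefore $\EE\prod_jY_je^{cM_j}\le1$. On $G$ we have $\sum M_j>D$, and \eqref{e1} follows.

The Erd\H os--Tur\'an inequality with frequencies up to $e^D$ now gives \eqref{e2}, after decreasing $c$.

Finally, $G$ is determined by the letters up to the first $j$ with $|u\rho_j|<1$, and at that time $|u\rho_j|\ge r_*$. Conditioning on these letters gives $\PP(G^c\cap\{uX\in I\})\ll\pi_D(u)|I|^\gamma$. Together with \eqref{e2} this proves \eqref{e3}.
\end{proof}

\begin{cor}\label{errors}
Assume \eqref{indep}. If $m\ge0$, $L\ge1$ and the arcs $I_n$ have length at most $\delta\in(0,1]$, then
\[
\sum_{m\le n<m+L}\big|\PP(b^nX\in I_n\mid\G_m)-|I_n|\big|\ll L^{\theta+\eps}\delta^{\gamma-\eps}.
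\]
\end{cor}

\begin{proof}
By \eqref{split}, the frequencies $b^n\rho_{S_m}$ have absolute value in $[1,e^{L'}]$ with $2\le L'\ll L$. Apply \eqref{e3} to $X'$ and translates of the arcs, with $D=2+(\log(L'/\delta))^2$. By Lemma \ref{key}(b) the sum is $\ll L^\theta K(D)\delta^\gamma+Le^{-cD}$. Here $K(D)\ll(L/\delta)^\eps$ and $Le^{-cD}\ll\delta$.
\end{proof}

The next lemma plays the role of the separation hypothesis in \cite[Lemma 2]{BC}. Once the poor times are removed, the targets in one block have bounded overlap on average.

\begin{lem}\label{block}
Assume \eqref{indep}. There is $c_1>0$ with the following property. If $m\ge0$, $M$ is large, $M^{-2}\le\delta\le M^{-1}$ and the arcs $I_n$ have length $\delta$, then
\[
\PP\big(b^nX\in I_n\text{ for some }m\le n<m+M\ \big|\ \G_m\big)\ge c_1M\delta .
\]
\end{lem}

\begin{proof}
All probabilities in this proof are conditional on $\G_m$. Put
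\[
L=\lfloor M^{\gamma/2}\rfloor,\qquad D=(\log M)^2,\qquad w=\lceil\log_b(1/\delta)\rceil,
\]
so that $w\le L$. Cut the block into groups of $L$ consecutive indices, dropping an incomplete last group. Suppose $n$ lies in the group starting at $n'$. Let $G_n$ be the event that $b^n\rho_{S_{n'}}$ is not $D$-poor for the sequence of letters after time $S_{n'}$. Put
\[
B_n=G_n\cap\{b^nX\in I_n\},\qquad Z=\sum_n1_{B_n}.
\]
By \eqref{e2},
\begin{equation}\label{one}
\PP(B_n\mid\G_{n'})=\delta\,\PP(G_n\mid\G_{n'})+O(M^{-3})\le2\delta .
\end{equation}
By Lemma \ref{key}(b), the sum of $\PP(G_n^c\mid\G_{n'})$ over a group is $\ll L^{1/2}K(D)=o(L)$. Thus $\EE Z\ge M\delta/2$.

Since $|b^n\rho_{S_{n+w}}|<\delta/r_*<1$, the event $G_n$ belongs to $\G_{n+w}$. Also $b^n|X-X_{n+w}|\ll\delta$. So there are arcs $I_n',I_n''$ of length $O(\delta)$ with
\[
B_n\subset B_n^*:=G_n\cap\{b^nX_{n+w}\in I_n'\}\subset G_n\cap\{b^nX\in I_n''\}.
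\]
Then $B_n^*\in\G_{n+w}$, and $\PP(B_n^*)\ll\delta$ by \eqref{e2}.

If $l\ge n+2L$, the group of $l$ starts after $n+w$, so \eqref{one} gives $\PP(B_l\mid\G_{n+w})\le2\delta$. If $n\le l<n+2L$, then \eqref{crude} gives $\PP(B_l\mid\G_{n+w})\ll\delta^\gamma+b^{-\gamma(l-n)}$. Hence
\[
\sum_{l\ge n}\PP(B_n\cap B_l)\ll\delta\,(M\delta+L\delta^\gamma+1)\ll\delta .
\]
So $\EE Z^2\ll M\delta$, and $\PP(Z>0)\ge(\EE Z)^2/\EE Z^2\gg M\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{div}]
Put $M_k=4^k$ and $\delta_k=\min(|I_{2M_k}|/3,\,1/M_k)$. By monotonicity and condensation, $\sum M_k\delta_k=\infty$. The sum still diverges if we keep only the large $k$ with $\delta_k\ge M_k^{-2}$.

For such $k$ and $M_k\le n<2M_k$, let $I_n'$ and $I_n''$ be the arcs concentric with $I_n$ of lengths $\delta_k$ and $2\delta_k$. Let $U_k\in\G_{M_{k+1}}$ be the event that $b^nX_{M_{k+1}}\in I_n''$ for one of these $n$. We have $b^n|X-X_{M_{k+1}}|\ll b^{-2M_k}=o(\delta_k)$. Therefore
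\[
\bigcup_{M_k\le n<2M_k}\{b^nX\in I_n'\}\subset U_k\subset\bigcup_{M_k\le n<2M_k}\{b^nX\in I_n\}.
\]
Lemma \ref{block} gives $\PP(U_k\mid\G_{M_k})\ge c_1M_k\delta_k$. So, for any $k_0$, the probability that none of the retained $U_k$ with $k\ge k_0$ occurs is at most $\prod(1-c_1M_k\delta_k)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bc}]
By \cite[Theorem 1]{BC}, a sequence $\{y_n\}$ is BC if there is $c>0$ such that every arc $J$ satisfies
\[
\liminf_{N\to\infty}\lambda\Big(J\cap\bigcup_{n\le N}B(y_n,1/N)\Big)\ge c|J|.
\]
Arcs can be approximated from inside by arcs with rational endpoints. So it suffices to prove this almost surely for a fixed $J$, with $c$ independent of $J$.

Let $N$ be large, $M=\lceil\sqrt N\rceil$ and $q=\lfloor N/(2M)\rfloor$. For $1\le i\le q$ put
\[
W_i=\bigcup_{(2i-1)M\le n<2iM}B\Big(b^nX_{(2i+1)M},\frac3{4N}\Big).
\]
This set is determined by $\G_{(2i+1)M}$. It contains the balls of radius $1/(2N)$ about the corresponding points $b^nX$, and it lies in the union of those of radius $1/N$. Let $Z_i=\lambda(J\setminus(W_1\cup\dots\cup W_i))$, with $Z_0=|J|$. Apply Lemma \ref{block} with $I_n=B(y,1/(2N))$ and integrate over the points $y\in J$ not yet covered. This gives
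\[
\EE(Z_{i-1}-Z_i\mid\G_{(2i-1)M})\ge c_1\frac MNZ_{i-1}.
\]
Also $0\le Z_{i-1}-Z_i\le2M/N$. By Azuma's inequality, outside an event of probability $\exp(-cN^{1/4})$,
\[
Z_0-Z_q\ge c_1\frac MN\sum_{i=1}^qZ_{i-1}-N^{-1/8}\ge\frac{c_1}4Z_q-N^{-1/8}.
\]
These probabilities are summable in $N$. So almost surely, for all large $N$, the covered measure $Z_0-Z_q$ is at least $\frac{c_1}{4+c_1}|J|-N^{-1/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Write $\psi_n=|I_n|$ and $\kappa=\theta+\eps$. Take $\eps$ so small that $\kappa<1$ and $\eps<\gamma$, and so that $\kappa<\gamma-\eps$ unless the lengths are constant. For $2^i\le N$ we have $\psi_{2^i}\le\min(1,\Psi(N)2^{-i})$. Hence
\begin{equation}\label{dyadic}
\sum_{2^i\le N}2^{i\kappa}\psi_{2^i}^{\gamma-\eps}\ll(1+\Psi(N))^\kappa .
\end{equation}
For constant lengths this holds simply because $N\ll\Psi(N)$.

Let $w_n=\lceil\log_b(1/\psi_n)\rceil$ and $A_n=\{b^nX\in I_n\}$. As in Lemma \ref{block}, there are an event $A_n^*\in\G_{n+w_n}$ and an arc $I_n^*$ of length $O(\psi_n)$ with $A_n\subset A_n^*\subset\{b^nX\in I_n^*\}$. Put
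\[
\psi_n^*=\psi_n+\PP(b^nX\in I_n^*),\qquad\Psi^*(N)=1+\sum_{n\le N}\psi_n^* .
\]
Corollary \ref{errors}, applied on the ranges $[2^i,2^{i+1})$, and \eqref{dyadic} give $\Psi^*(N)\asymp1+\Psi(N)$. If $\Psi$ is bounded, then $\sum\PP(A_n)<\infty$ and the Borel--Cantelli lemma finishes the proof. Assume from now on that $\Psi$ is unbounded.

Put $Y_n=1_{A_n}-\psi_n$ and fix $n\le N$. Let $2^{i_0}$ be the least power of $2$ exceeding $C\log(2/\psi_n)$, where $C$ is so large that $\sum_{i\ge i_0}2^ib^{-\gamma2^i}\ll\psi_n$.

For $l\ge n$, \eqref{crude} gives $\PP(A_l)\ll\psi_n^\gamma$ and $\PP(A_l\mid\G_{n+w_n})\ll\psi_n^\gamma+b^{-\gamma(l-n)}$. Thus
\[
\sum_{n\le l<n+2^{i_0}}|\EE Y_nY_l|\ll\psi_n^*\,(2^{i_0}\psi_n^\gamma+1)\ll\psi_n^* .
\]

For $i\ge i_0$ put $\widetilde Y=\EE(Y_n\mid\G_{n+2^i})$, so that $\EE|\widetilde Y|\le\psi_n^*$. We have $\widetilde Y=Y_n$ unless $b^nX$ is within $O(b^{-2^i})$ of an endpoint of $I_n$. By \eqref{crude}, $\EE|Y_n-\widetilde Y|\ll b^{-\gamma2^i}$. Corollary \ref{errors} now gives
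\[
\sum_{n+2^i\le l<n+2^{i+1}}|\EE Y_nY_l|\ll2^ib^{-\gamma2^i}+\psi_n^*\,2^{i\kappa}\psi_{2^i}^{\gamma-\eps}.
\]
Sum over $i$ with $2^i\le N$ using \eqref{dyadic}, and then over $n$. With $\Phi=(\Psi^*)^{1+\kappa}$ we obtain, for all $0\le M<N$,
\[
\EE\Big(\sum_{M<n\le N}Y_n\Big)^2\ll\Psi^*(N)^\kappa\big(\Psi^*(N)-\Psi^*(M)\big)\le\Phi(N)-\Phi(M).
\]
Moreover $\Phi\to\infty$ and $\psi_n\le\min(1,\Phi(n)-\Phi(n-1))$. Under these conditions the G\'al--Koksma lemma \cite[Lemma 1.5]{Ha} states that $\sum_{n\le N}Y_n\ll\Phi(N)^{1/2}\log^2(2+\Phi(N))$ almost surely. This proves the theorem.
\end{proof}

\section{Separated colourings}

This section proves Lemma \ref{key}. It follows from the next statement, which says that poor frequencies are very rare in any multiplicative family transverse to the drift. Distances in $\R^s$ and $\R^{s+1}$ are taken in the maximum norm.

\begin{lem}\label{few}
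Let $V\subset\R^s$ be a linear subspace with $\chi\notin V$, and let $A\ge1$. Let $L\ge2$, $D\ge2+(\log L)^2$ and $\xi\in\R$. Suppose that $R\subset\Gamma$, that $v(R)$ lies in a translate of $V$ and has diameter at most $AL$, and that $e^{L/4}\le|\xi g|\le e^L$ for all $g\in R$. Then
\[
\sum_{g\in R}\pi_D(\xi g)\le K(D),
\]
where the constant in $K$ may also depend on $V$ and $A$.
\end{lem}

Its proof needs a combinatorial lemma and an arithmetic one. Consider a colouring of $R\times J$, where $R\subset\Z^s$ and $J$ is a finite interval of integers. The sets $\{g\}\times J$ are the \emph{rows}. A \emph{run} in a row is a non-empty subinterval of $J$, not necessarily maximal, on which that row has one colour. Its length is its cardinality.

\begin{lem}\label{colour}
Let $L\ge2$ and $D\ge2+\log L$, and let $R\subset\Z^s$ have diameter at most $DL$. Suppose that $R\times J$ is coloured so that:
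\begin{enumerate}
\item[(i)] every row is a union of at most $D$ runs;
\item[(ii)] every row has two runs of different colours, each of length at least $L/D$;
\item[(iii)] if $P,P'$ have one colour and $Q,Q'$ have one other colour, then
\[
|P-P'|\le D\,(|P-Q|+|P'-Q'|).
\]
\end{enumerate}
Then $\#R\le\exp(C(\log D)^2)$, with $C$ depending only on $s$.
\end{lem}

Condition (iii) says that two given colours can come close to each other in essentially one place. In rows far from that place, a third colour must lie between them. We repeat this observation at smaller and smaller scales until it conflicts with (i).

\begin{proof}
Call a row \emph{$(q,\ell)$-rich} if it has disjoint runs $J_0<\dots<J_q$ of length at least $\ell$, with consecutive ones of different colours. Put $\Lambda=4D^2$ and $B=(2\Lambda^3)^s$. For an integer $q\ge1$ and a real $H>0$, let $f(q,H)$ be the largest size of a subset of $R$ that has diameter at most $H$ and contains a $(q,\Lambda H)$-rich row. Set $f(q,H)=0$ if there is no such subset.

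By (i), $f(q,H)=0$ for $q\ge D$. Trivially $f(q,H)\le B$ for $H<\Lambda^3$. We claim that for $H\ge\Lambda^3$,
\begin{equation}\label{rec}
f(q,H)\le f(q,H/\Lambda)+B\,f(\lceil3q/2\rceil,H/\Lambda^3).
\end{equation}
Let $R'$ be a set as in the definition of $f(q,H)$. Let $g_0$ be its rich row, with runs $J_0,\dots,J_q$ of colours $\alpha_0,\dots,\alpha_q$.

\emph{The long runs persist.} Let $g\in R'$. By (i), $J_i$ contains a run $J_i'$ of row $g$ of length at least $\Lambda H/D=4DH$. Suppose its colour is not $\alpha_i$. Apply (iii) with $P,P'$ the endpoints of $J_i'$ in row $g_0$, and $Q,Q'$ the same endpoints in row $g$. This gives $4DH-1\le2DH$, which is false. So every row of $R'$ is $(q,4DH)$-rich, with the same colours $\alpha_0,\dots,\alpha_q$.

Put $\ell=H/\Lambda^2$. Call $i\in\{1,\dots,q\}$ a \emph{contact} of row $g$ if that row has points of colours $\alpha_{i-1}$ and $\alpha_i$ at distance at most $2D\ell$.

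\emph{Rows with more than $q/2$ contacts.} Any two such rows share a contact. By (iii) their distance is at most $4D^2\ell=H/\Lambda$. They are all $(q,H)$-rich, so there are at most $f(q,H/\Lambda)$ of them.

\emph{Rows with at most $q/2$ contacts.} Suppose $i$ is not a contact of row $g$. In $[\max J_{i-1}',\min J_i']$ choose $j<j'$ of colours $\alpha_{i-1}$ and $\alpha_i$ respectively, with $j'-j$ minimal. The points strictly between them have neither colour, and there are at least $D\ell$ of them. By (i) they contain a run of length at least $\ell$. Inserting such a run for every non-contact shows that the row is $(\lceil3q/2\rceil,\ell)$-rich. Split these rows into at most $B$ sets of diameter at most $H/\Lambda^3=\ell/\Lambda$. Each set has at most $f(\lceil3q/2\rceil,H/\Lambda^3)$ elements. This proves \eqref{rec}.

Let $f(q)=\sup_{H\le L}f(q,H)$. Iterating \eqref{rec} in its first term at most $\log L\le D$ times gives
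\[
f(q)\le B+BD\,f(\lceil3q/2\rceil).
\]
Starting from $q=1$, we reach $q\ge D$ in $O(\log D)$ steps. Thus $f(1)\le(2BD)^{O(\log D)}$. Finally, split $R$ into at most $(2D^2\Lambda)^s$ sets of diameter at most $L/(D\Lambda)$. By (ii) each has at most $f(1)$ elements.
\end{proof}

The colours will be elements of $F$ obtained by rounding. Following nearest integers along a geometric progression is the method of Pisot and of Erd\H os \cite{Er2}. Cutting a sparse expansion at its long gaps also appears in Stewart's work on digits \cite{St}, which was applied to the Cantor measure in \cite{ACY}.

Let $h$ be the absolute logarithmic Weil height. For $y\in F$, let $\overline{|y|}$ be the largest modulus of a conjugate of $y$. Let $\den y$ be the least positive integer whose product with $y$ is an algebraic integer. We use the standard facts (see \cite[Chapter 1]{BG}) that
\[
h(yz^{\pm1})\le h(y)+h(z),\qquad h(y)\asymp\log\den y+\log^+\overline{|y|},
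\]
and that
\begin{equation}\label{norm}
h(\pm g)\asymp|v(g)|\qquad(g\in\Gamma).
\end{equation}
The last holds because, by the theorems of Kronecker and Northcott, the logarithmic embedding maps $\Gamma$ injectively onto a discrete group, and $h$ is a weighted $\ell^1$ norm of the image.

For real $u$, let $a(u)$ be the element of $F$ such that $\Tr(a(u)\zeta_l)$ is the integer nearest to $u\tau\zeta_l$ for every $l$, with ties rounded down. Here $\Tr$ is the trace from $F$ to $\Q$. Clearly $a(u)=0$ when $|u|$ is small enough, and $a(u)\neq0$ when $|u|$ is large enough.

\begin{lem}\label{round}
For $u\in\R$ and non-zero $z\in F$ we have $h\big(a(zu)-za(u)\big)\ll1+h(z)$. Moreover, there is $\eta>0$ such that $a(r_iu)=r_ia(u)$ whenever $\Delta(u)<\eta$ and $\Delta(r_iu)<\eta$.
\end{lem}

\begin{proof}
The $\Q$-linear map $E_u(y)=u\tau y-\Tr(a(u)y)$ from $F$ to $\R$ is bounded by $\Delta(u)$ on the basis $(\zeta_l)$. Hence $|E_u(y)|\ll\Delta(u)\overline{|y|}$. Put $\beta=a(zu)-za(u)$. Then $\Tr(\beta\zeta_l)=E_u(z\zeta_l)-E_{zu}(\zeta_l)$, and so
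\[
\overline{|\beta|}\ll\overline{|z|}\,\Delta(u)+\Delta(zu).
\]
Every value of $a$ is an integer combination of the basis dual to $(\zeta_l)$. Thus $\den\beta\ll\den z$, and the height bound follows. For $z=r_i$ and small $\eta$, all conjugates of the algebraic integer $(\den\beta)\beta$ have modulus less than $1$. So $\beta=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{few}]
Since $\#R\le(AL+1)^s$, we may assume that $L\ge D$ and that $L$ is large. Then $D$ is large too. Let $J=\{0,\dots,\lceil C_1L\rceil\}$, where $C_1$ is a large constant.

Because $\chi\notin V$, there is $c_0>0$ with $|y+t\chi|\ge c_0\max(|y|,|t|)$ for all $y\in V$ and $t\in\R$. Let $\Omega$ be the event that
\[
|v(\rho_j/\rho_{j'})-(j-j')\chi|\le\tfrac{c_0}2|j-j'|+D\quad\text{for all }j,j'\in J.
\]
Hoeffding's inequality gives $\PP(\Omega^c)\ll L^2e^{-cD}$. Since $D\ge(\log L)^2$, we get $\#R\cdot\PP(\Omega^c)\ll1$. It therefore suffices to fix $\omega\in\Omega$ and to bound the size of
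\[
R_\omega=\{g\in R:\ \xi g\text{ is $D$-poor for }\omega\}.
\]

Identify $R_\omega$ with its image in $\Z^s$. For $g\in R_\omega$, let $k_g\le e^D$ be an integer witnessing that $\xi g$ is poor. For $P=(g,j)\in R_\omega\times J$ put $z_P=k_g\,g\rho_j\in F$, and give $P$ the colour
\[
a(\xi z_P)/z_P\in F .
\]
By \eqref{norm}, the definition of $\Omega$ and the bound $h(k_g/k_{g'})\le D$,
\begin{equation}\label{dist}
c|P-Q|-CD\le h(z_P/z_Q)\le C|P-Q|+D .
\end{equation}
We check the hypotheses of Lemma \ref{colour} with $D^2$ in place of $D$.

(i) Fix a row $g$ and consider its points with $\Delta(\xi z_P)\ge\eta$. At most $D$ of them have $|\xi g\rho_j|\ge1$. Since $\Delta(u)\ll|u|$, the others satisfy $e^{-D}\ll|\xi g\rho_j|<1$, so there are $O(D)$ of them. By Lemma \ref{round}, two adjacent points of the row have the same colour unless one of them is such a point. So the row is a union of $O(D)$ runs.

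(ii) For $j\le cL$ the number $|\xi z_P|\ge e^{L/4}r_*^j$ is large, so the colour is non-zero. By (i) there is a run of non-zero colour and length $\gg L/D$. For $j\ge C_1L/2$ the number $|\xi z_P|\le e^{2L}|\rho_j|$ is small, so the colour is zero.

(iii) Let $P,P'$ have colour $\alpha$, and let $Q,Q'$ have colour $\alpha'\ne\alpha$. Then
\[
z_P(\alpha-\alpha')=a(\xi z_P)-\frac{z_P}{z_Q}\,a(\xi z_Q).
\]
By Lemma \ref{round} and \eqref{dist}, this non-zero number has height $\ll|P-Q|+D$. In the same way $z_{P'}(\alpha-\alpha')$ has height $\ll|P'-Q'|+D$. The quotient of the two numbers is $z_P/z_{P'}$. The lower bound in \eqref{dist} therefore gives
\[
|P-P'|\ll|P-Q|+|P'-Q'|+D\ll D\,(|P-Q|+|P'-Q'|),
\]
where the last step uses $|P-Q|\ge1$.

Lemma \ref{colour} now yields $\#R_\omega\le K(D)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
(a) By Carath\'eodory's theorem for cones, $\chi$ is a non-negative combination of linearly independent vectors among the $v(r_i)$. Extend these to a basis of the span of all the $v(r_i)$, and relabel so that this basis is $v(r_1),\dots,v(r_d)$. Let $V$ consist of the combinations of these $d$ vectors with coefficient sum $0$. Then $\chi\notin V$.

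Let $m=\lfloor L/(4\log(1/r_*))\rfloor$, so that $e^{L/4}\le|u\rho_m|\le e^L$. If $u$ is $D$-poor for $\omega$, then $u\rho_m$ is $D$-poor for $(\omega_{m+1},\omega_{m+2},\dots)$. Signs do not affect poorness, so
\[
\pi_D(u)\le\EE\,\pi_D(u|\rho_m|).
\]
Condition on the number of occurrences among $\omega_1,\dots,\omega_m$ of each letter other than $1,\dots,d$. The counts of $1,\dots,d$ are then multinomial with some total $m'$. By Stirling's formula, each count vector has probability $\ll(1+m')^{-(d-1)/2}$. Distinct count vectors give distinct values of $v(\rho_m)$. These values lie in one translate of $V$ and form a set of diameter $O(L)$. By Lemma \ref{few},
\[
\pi_D(u)\le K(D)\,\EE(1+m')^{-(d-1)/2}.
\]
The variable $m'$ is binomial, with $m$ trials and a fixed positive success probability. So the last expectation is $\ll L^{-(d-1)/2}$.

(b) Apart from $O(1)$ terms, the sum is covered by $O(\log L)$ ranges $e^{L'/2}\le|\xi b^n|\le e^{L'}$ with $2\le L'\le L$. Each range contains $O(L')$ consecutive values of $n$. Since $\log L\le D$, it suffices to bound the sum over one range.

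If $\chi\notin\R\,v(b)$, Lemma \ref{few} with $V=\R\,v(b)$ bounds it by $K(D)$. If $\chi\in\R\,v(b)$, then $d\ge2$ by \eqref{indep}, and part (a) gives the bound $(L')^{(3-d)/2}K(D)$. This is at most $K(D)$ for $d\ge3$, and at most $L^{1/2}K(D)$ in the critical case $d=2$.
\end{proof}

\begin{rem}
The assumption $b\in F$ was used only to apply Lemma \ref{few} to the powers of $b$. Using part (a) instead, we see that Theorems \ref{div} and \ref{bc} hold for every real $b>1$ when $d\ge2$. Likewise Theorem \ref{count} holds with $\theta=0$ for every real $b>1$ when $d\ge3$.
\end{rem}

\section{Fourier decay}

Put $\widehat\mu(u)=\int e(ux)\,d\mu(x)$. Li and Sahlsten \cite{LS} proved that $\widehat\mu(u)\ll(\log|u|)^{-c}$ for some $c>0$ when some $\log|r_i|/\log|r_j|$ is irrational and not Liouville; see also Varj\'u and Yu \cite{VY}. For algebraic ratios the key lemma identifies the exponent. The base $b$ and condition \eqref{indep} play no part here.

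\begin{thm}\label{fourier}
If $\mu$ has algebraic ratios of rank $d$, then for every $\eps>0$,
\[
|\widehat\mu(u)|\ll(\log|u|)^{-\frac{d-1}2+\eps}\qquad(|u|\ge e^2).
\]
\end{thm}

\begin{proof}
Take $L=\log|u|$ and $D=2+(\log L)^2$. By \eqref{e1} with $k=1$ and Lemma \ref{key}(a),
\[
|\widehat\mu(u)|\le\pi_D(u)+e^{-cD}\le L^{-(d-1)/2}K(D)+e^{-cD}.
\]
Here $K(D)\ll L^\eps$, and $e^{-cD}$ decays faster than any power of $L$.
\end{proof}

The exponent cannot be increased for any $d$. The following example adapts Erd\H os's argument for Pisot numbers \cite{Er1}.

\begin{ex}\label{slow}
Let $q_1,\dots,q_d$ be distinct odd primes. For each $i$, give the maps $x/q_i-1$, $x/q_i$ and $x/q_i+1$ the weights $\frac1{4d}$, $\frac1{2d}$ and $\frac1{4d}$. Then
\[
\widehat\mu(u)=\EE\prod_{j\ge0}\cos^2(\pi u\rho_j).
\]
Let $u=(q_1\cdots q_d)^n$. With probability $\gg n^{-(d-1)/2}$, each ratio occurs exactly $n$ times in the first $dn$ steps. In that event $u\rho_j$ is an integer for $j\le dn$, and $0<u\rho_{dn+i}\le3^{-i}$ for $i\ge1$. The product is then at least $\prod_{i\ge1}\cos^2(\pi3^{-i})>0$. It is non-negative in every case, so $\widehat\mu(u)\gg(\log u)^{-(d-1)/2}$.
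\end{ex}

\section{Critical pairs}

For a critical pair, the walk $v(\rho_j)$ is recurrent modulo $v(b)$. Each return can give the orbit an unusually good chance to hit a small target.

\begin{prop}\label{crit}
Let $q\ge3$ be odd, and let $k\ge l\ge1$ be coprime integers. Put
\[
p=\frac k{k+l},\qquad b=q^k2^l,\qquad\gamma=\frac{\log(1/p)}{\log q}.
\]
Let $\mu$ be given by $f_0(x)=x/q$ and $f_1(x)=(x+1)/2$, with weights $p$ and $1-p$. Then \eqref{frost} holds with this $\gamma$, \eqref{indep} holds, and $(\mu,b)$ is critical. For every $\kappa<1/(2\gamma)$ and $\mu$-almost every $x$,
\[
\|b^nx\|<n^{-\kappa}\quad\text{for infinitely many }n.
\]
\end{prop}

\begin{proof}
The rank is $2$ and $\chi=-v(b)/(k+l)$, so \eqref{indep} holds and the pair is critical. The intervals $f_0[0,1]$ and $f_1[0,1]$ are disjoint, while $p=q^{-\gamma}$ and $1-p\le2^{-\gamma}$. So each cylinder interval $J$ has $\mu(J)\le|J|^\gamma$, and \eqref{frost} follows.

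Consider the walk on $\Z$ that moves by $+l$ at a letter $0$ and by $-k$ at a letter $1$. It has mean zero and bounded steps. Hence it is recurrent, and its return time exceeds $t$ with probability $O(t^{-1/2})$. At the $i$-th return to $0$, the letters $0$ and $1$ have occurred $kn_i$ and $ln_i$ times for some integer $n_i$. By the Marcinkiewicz--Zygmund strong law, $n_i=O(i^{2+\eps})$ almost surely for every $\eps>0$.

The composition of the maps up to that return has the form $x\mapsto(x+z)/b^{n_i}$ with $z\in\Z$. So $b^{n_i}X$ is congruent mod $1$ to the point coded by the remaining letters.

For $i\ge2$, let $E_i$ be the event that the next excursion begins with $\lceil\log i/\log(1/p)\rceil$ letters $0$. These events concern different excursions, so they are independent. Also $\PP(E_i)\ge p/i$. Hence infinitely many of them occur almost surely. On $E_i$ we have
\[
\|b^{n_i}X\|\le i^{-1/\gamma}\ll n_i^{-1/((2+\eps)\gamma)}.
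\]
Taking $\eps$ small gives the claim.
\end{proof}

\begin{ex}\label{ten}
Take $q=5$ and $k=l=1$. Then $b=10$ and $1/(2\gamma)>1.16$. Almost every $x$ is normal in base $10$, and its orbit is BC by Theorem \ref{bc}. Nevertheless $\|10^nx\|<n^{-1.16}$ infinitely often, although $\sum n^{-1.16}$ converges.
\end{ex}

\begin{rem}
Take $q=3$ and let $p$ decrease to $3^{-1/2}$ through rational values. Then $\gamma$ increases to $\frac12$, and the convergence statement fails for each of these measures. So the threshold $\frac12$ in Theorem \ref{count} and Corollary \ref{zeroone} cannot be lowered.
\end{rem}

\begin{ques}
Does Theorem \ref{div} hold under \eqref{indep} for arbitrary real ratios? We know no substitute for Lemma \ref{round} in that setting.
\end{ques}

\begin{thebibliography}{99}

\bibitem{Al} A. Algom, \emph{Recent progress on pointwise normality of self-similar measures}, preprint, 2025.

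\bibitem{ABS} A. Algom, S. Baker and P. Shmerkin, \emph{On normal numbers and self-similar measures}, Adv. Math. 399 (2022).

\bibitem{ACY} D. Allen, S. Chow and H. Yu, \emph{Dyadic approximation in the middle-third Cantor set}, arXiv:2005.09300.

\bibitem{Ba} S. Baker, \emph{Approximating elements of the middle third Cantor set with dyadic rationals}, arXiv:2203.12477.

\bibitem{Ban} P. Bandi, \emph{Averaged Fourier estimates and dyadic approximation on the Cantor set}, arXiv:2606.27034.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge Univ. Press, 2006.

\bibitem{BC} M. Boshernitzan and J. Chaika, \emph{Borel--Cantelli sequences}, arXiv preprint, October 2009.

\bibitem{Ca} J. W. S. Cassels, \emph{On a problem of Steinhaus about normal numbers}, Colloq. Math. 7 (1959).

\bibitem{CY} S. Chow and H. Yu, \emph{On a conjecture of Velani}, arXiv:2610.28839.

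\bibitem{DLWW} X.-R. Dai, B. Li, B. Wang and Y.-F. Wu, \emph{Metric results for dyadic approximation on the middle-third Cantor set}, arXiv:2606.25305.

\bibitem{Er1} P. Erd\H os, \emph{On a family of symmetric Bernoulli convolutions}, Amer. J. Math. 61 (1939).

\bibitem{Er2} P. Erd\H os, \emph{On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. 62 (1940).

\bibitem{FL} D.-J. Feng and K.-S. Lau, \emph{Multifractal formalism for self-similar measures with weak separation condition}, J. Math. Pures Appl. 92 (2009).

\bibitem{Ha} G. Harman, \emph{Metric Number Theory}, Oxford Univ. Press, 1998.

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Equidistribution from fractal measures}, Invent. Math. 202 (2015).

\bibitem{LS} J. Li and T. Sahlsten, \emph{Trigonometric series and self-similar sets}, J. Eur. Math. Soc. 24 (2022).

\bibitem{PVZZ} A. Pollington, S. Velani, A. Zafeiropoulos and E. Zorin, \emph{Inhomogeneous Diophantine approximation on $M_0$-sets with restricted denominators}, Int. Math. Res. Not. (2022).

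\bibitem{SSS} S. Saglietti, P. Shmerkin and B. Solomyak, \emph{Absolute continuity of non-homogeneous self-similar measures}, Adv. Math. 335 (2018).

\bibitem{Sch} W. M. Schmidt, \emph{On normal numbers}, Pacific J. Math. 10 (1960).

\bibitem{So} B. Solomyak, \emph{Fourier decay for self-similar measures}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{St} C. L. Stewart, \emph{On the representation of an integer in two different bases}, J. Reine Angew. Math. 319 (1980).

\bibitem{VY} P. Varj\'u and H. Yu, \emph{Fourier decay of self-similar measures and self-similar sets of uniqueness}, Anal. PDE 15 (2022).

\end{thebibliography}
\end{document}
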